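\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exam}[theorem]{Example}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\bb}{\mathbf{b}}
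\newcommand{\ee}{\mathsf{e}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\AH}{AH}
\DeclareMathOperator{\Disc}{Disc}

\begin{document}

\title[Projective ideals and Galois-Gauss sums]{Projective ideals and Galois-Gauss sums\\ in weakly ramified extensions of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L/K$ be a Galois extension of number fields with group $G$. We compute, in terms of Galois-Gauss sums, the element of $K_0(\ZZ[G],\QQ^c[G])$ attached to any $G$-stable fractional ideal of $L$ that is projective over $\ZZ[G]$. In odd degree this proves the conjecture $\fa_{L/K}=\fc_{L/K}$ of Bley, Burns and Hahn. In arbitrary degree, and allowing wild ramification above $2$, it extends Taylor's root number theorem to all weakly ramified extensions and determines the class of the square root of the inverse different, together with its metric and hermitian invariants.
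\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $L/K$ be a finite Galois extension of number fields with group $G$. Our aim is to determine the Galois structure, with its metric and hermitian refinements, of every $G$-stable fractional ideal of $L$ that is projective over $\ZZ[G]$.

Such ideals exist precisely when $L/K$ is weakly ramified, that is, when all second lower ramification groups are trivial (see K\"ock \cite{Koeck}). Two of them have been studied in depth. If $L/K$ is tame, then $\cO_L$ is projective, and Taylor \cite{Taylor81} proved that its class in the locally free classgroup $\Cl(G)$ is the root number class $W_{L/K}$. The other is the square root $\cA_{L/K}$ of the inverse different, whose study began with Erez \cite{Erez} and Erez and Taylor \cite{ET}.

For weakly ramified extensions of odd degree, Bley, Burns and Hahn \cite{BBH} defined an element $\fa_{L/K}$ of the relative group $K_0(\ZZ[G],\QQ^c[G])$ that compares $\cA_{L/K}$ with Galois-Gauss sums twisted by the second Adams operator. Their main theorem \cite[Th.~5.1]{BBH} says that $\fa_{L/K}$ has finite order and is supported at the wild primes, and that its projections are the error terms in formulas for the class, the arithmetic class and the discriminant of $\cA_{L/K}$. They conjectured \cite[Conj.~10.7]{BBH} that $\fa_{L/K}$ is equal to an elementary invariant $\fc_{L/K}$ made from Frobenius elements.

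Building on work of Pickett and Vinatier \cite{PV} and of Bley and Cobbe \cite{BC}, they proved this when each wild place is absolutely unramified, with abelian decomposition group and cyclic inertia group. They verified some further cases by computer. Kuang \cite[Th.~1.3]{Kuang1} later bounded the order of $\fa_{L/K}$ for $p$-extensions of fields in which $p$ is unramified.

Less is known in even degree. Erez conjectured that $[\cA_{L/K}]=W_{L/K}$ whenever $\cA_{L/K}$ exists and is projective, and Caputo and Vinatier \cite{CV} proved this for tame, locally abelian extensions. Agboola, Burns, Caputo and Kuang \cite[Th.~1.5, Th.~1.7]{ABCK} showed that for general tame extensions one must add a class, sometimes non-zero, that is defined by signs of Galois-Jacobi sums. They asked whether their formula survives wild ramification \cite[Rem.~1.6]{ABCK}. Kuang \cite[Th.~1.4]{Kuang2} extended the methods of \cite{BBH} to even degree, under the three local conditions above and with no wild ramification above $2$, and asked whether $\fa_{L/K}=\fc_{L/K}$ in every degree.

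We shall remove all of these restrictions. Theorem \ref{thm ideals} computes the element of $K_0(\ZZ[G],\QQ^c[G])$ attached to an arbitrary projective ideal. Theorem \ref{thm a} shows that, whenever $\cA_{L/K}$ exists and is projective,
\[ \fa_{L/K}=\fc_{L/K}+\delta_G(s^{(2)}_{L/K})+\fs(W\varepsilon).\]
Here the second term is given by the Swan conductors at $2$-adic places, and the third by explicit signs attached to the irreducible symplectic characters of $G$. Both vanish in odd degree, so the conjecture of Bley, Burns and Hahn is true. We also show that all three error terms in their main theorem are zero (Corollary \ref{cor odd}). On the other hand, the second term has infinite order as soon as a $2$-adic place ramifies wildly. The answer to Kuang's question is therefore negative, however the signs at symplectic characters are normalised.

In $\Cl(G)$ we obtain two formulas (Corollaries \ref{cor B} and \ref{cor A}). For the first, put $\cB_{L/K}:=\prod_w\fp_w^{1-|P_w|}$, where $P_w$ is the wild inertia group of the place $w$ of $L$. This ideal is $\cO_L$ if $L/K$ is tame, and for every weakly ramified extension we prove
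\[ [\cB_{L/K}]=W_{L/K}.\]
The second formula is
\[ [\cA_{L/K}]=W_{L/K}+t(\varepsilon^{\rm t}).\]
The last class is defined in the same way as $W_{L/K}$, but with the root number of $\chi$ replaced by the parity of the number of \emph{tamely ramified} irreducible symplectic constituents in the local components of $\chi$. Vinatier's conjecture \cite{Vinatier} is the case of odd degree. The formula of \cite{ABCK} is the tame case, and Example \ref{ex quaternion} shows that its expression in terms of Galois-Jacobi sums can fail under wild ramification.

All of this follows from one local result, Theorem \ref{thm local}. Its proof rests on the construction of a normal basis generator whose resolvend is a product of Artin-Hasse exponentials \emph{inside the group ring} of the wild inertia group. Such products form a group, isomorphic to the group of characters of a $\ZZ_p$-lattice. The wild parts of the resolvents and of the Gauss sums are both governed by characters of this lattice. The non-abelian congruences between them then reduce to the field of values of a single character, which is known from the Galois action on Gauss sums.

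The use of $p$-adic exponentials and Lubin-Tate theory to generate $\cA_{L/K}$ locally is due to Pickett \cite{Pickett}, and was developed for abelian extensions in \cite{PV} and by Pickett and Thomas \cite{PT}. Splitting a weakly ramified extension after an unramified base change, and multiplying generators of the pieces, follows Johnston \cite{Johnston}. Other debts are recorded where they arise.

\section*{\large Part I: The local theory}

In this part we compare norm resolvents with Galois-Gauss sums for weakly ramified extensions of $p$-adic fields.

We write $\QQ^c$ for the algebraic closure of $\QQ$ in $\mathbb{C}$ and fix an embedding $\QQ^c\to\QQ_\ell^c$ for each prime $\ell$. The absolute Galois group of a field $N$ is $\Omega_N$. If $N$ is a $p$-adic field, then $\fp_N$ is its maximal ideal, $U_N^i$ its $i$-th unit group, $\fD_N$ its absolute different and $q_N=p^{f_N}$ the order of its residue field. The reciprocity map $\rec_N$ sends uniformisers to arithmetic Frobenius elements. The symbol $\Tr$ without subscript denotes the trace from a finite field to $\FF_p$.

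\section{Group determinants, resolvents and Galois-Gauss sums}

\subsection{Group determinants}
Let $\Gamma$ be a finite group and $R_\Gamma$ its ring of virtual characters. Write $\zeta(A)$ for the centre of a ring $A$. For a subfield $N$ of $\QQ^c$, or an algebraic extension $N$ of $\QQ_\ell$, we identify $\zeta(N[\Gamma])^\times$ with the group of $\Omega_N$-equivariant homomorphisms $R_\Gamma\to N^{c\times}$. The reduced norm of $u\in N[\Gamma]^\times$ is then the function $\Det(u)$ that sends the character of a representation $V$ to $\det(u\mid V)$. For $f,f'\in\zeta(\QQ_\ell^c[\Gamma])^\times$ we write
\[ f\sim_\ell f'\]
if $f/f'\in\Det(\cO_N[\Gamma]^\times)$ for some finite tame extension $N$ of $\QQ_\ell$. This relation is preserved by the maps induced by group homomorphisms $\Gamma\to\Gamma'$.

Let $\psi_2$ be the second Adams operator, and put $(m+n\psi_{2,*})(f):=f^m\cdot(f\circ\psi_2)^n$. The following results hold for every finite group $\Gamma$ and every finite unramified extension $N$ of $\QQ_\ell$.
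\begin{itemize}
\item[(D1)] If $f\in\zeta(N[\Gamma])^\times$ and $f\sim_\ell1$, then $f\in\Det(\cO_N[\Gamma]^\times)$. This is Taylor's fixed point theorem \cite[Chap.~8]{TaylorBook}.
\item[(D2)] The group $\Det(\cO_N[\Gamma]^\times)$ is stable under $\psi_{2,*}$. This is due to Cassou-Nogu\`es and Taylor \cite{CNT}; see also \cite[Chap.~9]{TaylorBook}.
\end{itemize}
Together they give
\begin{equation}\label{adams}
f\in\zeta(\QQ_\ell^{\ur}[\Gamma])^\times\ \text{ and }\ f\sim_\ell1\quad\Longrightarrow\quad\psi_{2,*}(f)\sim_\ell1.
\end{equation}

For a linear character $\lambda$ of a subgroup $H$ we put $\ee(\lambda):=|H|^{-1}\sum_{h\in H}\lambda(h)h^{-1}$, and we write $\ee_H$ for this idempotent when $\lambda$ is trivial. A \emph{symplectic} character is the character of a representation with an invariant non-degenerate alternating form. It is a sum of irreducible symplectic characters and of characters $\mu+\bar\mu$.

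\subsection{Resolvents and Gauss sums}
Let $F/E$ be a finite Galois extension of $p$-adic fields with group $\Gamma$, inertia group $I$ and wild inertia group $P$. Let $\sigma\in\Gamma$ be a lift of Frobenius. For a generator $a$ of $F$ over $E[\Gamma]$, the norm resolvent is
\[ \cN(a):=\prod_\omega\Det\Bigl(\sum_{g\in\Gamma}\omega(g(a))g^{-1}\Bigr),\]
where $\omega$ runs over a transversal of $\Omega_{\QQ_p}/\Omega_E$. Up to $\sim_p$ it depends only on the lattice $\cO_E[\Gamma]a$.

We write $\tau(\chi)=\tau(E,\chi)$ for the Galois-Gauss sum, normalised as in \cite{Froehlich}. It is additive, invariant under inflation and inductive in degree zero. If $\phi$ is a character of $N^\times$ of conductor $\fp_N^m$ and $\Psi_N$ is the standard additive character of $N$, then
\begin{equation}\label{gauss def}
\tau(N,\phi)=\sum_{u\in U_N^0/U_N^m}\phi(uc)\Psi_N(uc),\qquad c\,\cO_N=\fp_N^{-m}\fD_N^{-1}.
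\end{equation}
The unramified characteristic is $y:=\Det(1-\ee_I-\sigma\ee_I)$. Thus $y(\chi)=\det(-\sigma\mid V^I)$ if $V$ has character $\chi$, and $y$ is invariant under inflation and induction. We use two groups of known results.
\begin{itemize}
\item[(G1)] One has $\cN(a)/\tau\in\zeta(\QQ_p^{\ur}[\Gamma])^\times$, and $\tau\in\zeta(\QQ_\ell^{\ur}[\Gamma])^\times$ for $\ell\ne p$, and $(\psi_{2,*}-2)(\tau)\in\zeta(\QQ[\Gamma])^\times$. These follow from the Galois action formulas \cite[Th.~20A, Th.~20B]{Froehlich} and the identity $\det_{\psi_2(\chi)}=\det_\chi^2$.
\item[(G2)] If $F/E$ is tame and $\cO_F=\cO_E[\Gamma]a$, then $\cN(a)\sim_p\tau$ and $y\sim_p1$, and $\tau\sim_\ell y$ for $\ell\neq p$. These are the local theorems of Taylor \cite{Taylor81}; see \cite[Th.~29--31]{Froehlich}.
\end{itemize}

For a symplectic character $\chi$ of $\Gamma$, let $\nu(\chi)$ be the number of its irreducible symplectic constituents, counted with multiplicity. Let $\nu^{\rm t}(\chi)$ be the number of these that are trivial on $P$.

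\begin{lemma}\label{y sign}
If $\chi$ is symplectic, then $y(\chi)=1$ and $y(\psi_2(\chi))=(-1)^{\nu(\chi)}$.
\end{lemma}

\begin{proof}
Let $\phi\in R_\Gamma$ be real-valued. A pair of conjugate non-real characters of $\Gamma/I$ contributes $1$ to $y(\phi)$, as does a quadratic character, while the trivial character contributes $-1$. Hence $y(\phi)=(-1)^{\langle\phi,1\rangle}$. Irreducible orthogonal characters have even multiplicity in $\chi$. So $\langle\chi,1\rangle$ is even, and the Frobenius-Schur indicator $\langle\psi_2(\chi),1\rangle$ has the parity of $\nu(\chi)$.
\end{proof}

\subsection{The local theorem}\label{local statement}
Now assume that $F/E$ is weakly ramified. Then $P$ is elementary abelian. Put $e:=|I/P|$ and
\[ \fI_n=\fI_n(F):=\fp_F^{1+(n-1)|P|}\qquad(n\in\ZZ).\]
By \cite[Th.~1.1]{Koeck}, these are exactly the fractional ideals of $F$ that are free over $\cO_E[\Gamma]$, and an extension that is not weakly ramified has no free ideal. The different of $F/E$ has exponent $(e+1)|P|-2$. It is therefore a square if and only if $e$ is odd, and in that case $\cA_{F/E}=\fI_{(1-e)/2}$. Let $\cN_n$ be the norm resolvent of a generator of $\fI_n$.

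The Swan conductor of $\chi$ is $\sw(\chi)=e^{-1}(\chi(1)-\langle\chi,1\rangle_P)$, and we put
\[ s(\chi):=q_E^{\sw(\chi)}.\]
Let $C$ be a complement to $P$ in $I$. Let $\theta:C\to\mu_e$ be the character with $\theta(c)\equiv c(\pi)/\pi$ for a uniformiser $\pi$ of $F^P$. Define homomorphisms $m_n:R_\Gamma\to\ZZ$, for all $n\in\ZZ$, by
\[ m_0=0,\qquad m_{n+1}(\chi)-m_n(\chi)=\sum_{j=0}^{f_E-1}\langle\chi,\theta^{np^j}\rangle_C .\]
All complements are conjugate, so $m_n$ does not depend on $C$, and $\langle\chi,\theta^{np^j}\rangle_C$ depends only on $j$ modulo $f_E$. In particular, $p^{m_n}\in\zeta(\QQ_p[\Gamma])^\times$.

\begin{theorem}\label{thm local}
Let $p$ be any prime and $F/E$ any weakly ramified Galois extension of $p$-adic fields.
\begin{itemize}
\item[(i)] For every integer $n$ one has $\cN_n\sim_p p^{m_n}\,\tau\,s^{-1}y^{-2}$.
\item[(ii)] If $e$ is odd, then $\cN_{(1-e)/2}\sim_p(\psi_{2,*}-1)(\tau\,s^{-1}y^{-2})$.
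\item[(iii)] For $\ell\ne p$ one has $\tau\sim_\ell y$ and $s\sim_\ell1$.
\item[(iv)] There is an element $y^\flat$ of finite order in $\Det(\QQ[\Gamma]^\times)$ such that $y^\flat\sim_p1$ and $y^\flat\sim_\ell y$ for all $\ell\ne p$, and such that, if $e$ is odd, $y^\flat(\psi_2(\chi))=(-1)^{\nu^{\rm t}(\chi)}$ for every symplectic $\chi$.
\end{itemize}
\end{theorem}

The relation $\tau\sim_\ell y$ is not new, and underlies \cite[Th.~7.4]{BBH}. We include it because it comes out of the same computation. The proof of the theorem occupies the next three sections.

\section{A family of weakly ramified extensions}

\subsection{The construction}\label{standard}
Fix a $p$-adic field $E$, a positive integer $e$ prime to $p$, and an element $\pi$ such that $\pi^e$ is a uniformiser of $E$. Let $E'/E$ be a finite unramified extension containing $\mu_e$, and put $T:=E'(\pi)$. Then
\[ \Delta:=G(T/E)=C\rtimes\langle\sigma\rangle,\]
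where $C$ is the inertia group and $\sigma$ is the Frobenius lift that fixes $\pi$. For $\delta\in\Delta$ put $\theta(\delta):=\delta(\pi)/\pi\in\mu_e$.

Let $k$ be the residue field of $T$, of order $q=p^d$. Let $T_0$ be the maximal absolutely unramified subfield of $T$, with valuation ring $\cO_0$ and Frobenius $\varphi$. Write $[a]\in\cO_0$ for the Teichm\"uller lift of $a\in k$. Finally put
\[ M:=T(x),\qquad x^q-x=\pi^{-1}.\]

\begin{lemma}\label{lem M}\
\begin{itemize}
\item[(i)] $M/T$ is totally ramified and abelian of degree $q$. Its group $P$ consists of the elements $g_a:=\rec_T(1+\pi[a])$ for $a\in k$, and $g_a(x)\equiv x+[a]\pmod{\fp_M}$.
\item[(ii)] $M/E$ is Galois and weakly ramified. Its group is $P\rtimes\Delta$, where $\Delta$ is identified with the stabiliser of $\pi x$. One has $\delta g_a\delta^{-1}=g_{a'}$ with $[a']=\theta(\delta)\delta([a])$.
\item[(iii)] Every weakly ramified Galois extension $F/E$ whose tame ramification index is $e$ is contained in $M$ for a suitable choice of $E'$.
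\end{itemize}
\end{lemma}

\begin{proof}
(i) We use the Lubin-Tate group \cite{LT} of the polynomial $X^q-\pi X$, on which $\mu_{q-1}$ acts by scalars. If $\omega_1^{q-1}=\pi$ and $\omega_2:=\omega_1x$, then $\omega_2^q-\pi\omega_2=\omega_1$. So $\omega_1$ and $\omega_2$ are primitive division points of levels one and two. The element $x=\omega_2/\omega_1$ is fixed by $\rec_T(\mu_{q-1})$, and it has degree $q$ over $T$ since $|x|^q=|\pi|^{-1}$. Hence $M/T$ is abelian with norm group $\langle-\pi\rangle\times\mu_{q-1}\times U_T^2$. The element $\rec_T(1+\pi[a])$ fixes $\omega_1$. It sends $\omega_2$ to the formal sum of $\omega_2$ and $[a]\omega_1$, which is congruent to $\omega_2+[a]\omega_1$ modulo $\omega_1\omega_2$. This proves (i).

(ii) Since $\theta(\delta)^q=\theta(\delta)$, each $\delta\in\Delta$ extends to $M$ by $x\mapsto\theta(\delta)^{-1}x$. The formula for $\delta g_a\delta^{-1}$ is the equivariance of $\rec_T$. The element $1/x$ is a uniformiser of $M$, and $g_a(1/x)-1/x$ has valuation two if $a\ne0$. So $M/E$ is weakly ramified.

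(iii) Let $F^{\rm t}$ be the maximal tame subextension of $F/E$. Then $F^{\rm t}E^{\ur}=E^{\ur}(\pi)$, so $F^{\rm t}$ lies in a field $T'$ of the same form as $T$, with $T'/F^{\rm t}$ unramified. The extension $FT'/T'$ is abelian of exponent dividing $p$, and its only possible ramification break is $1$. Its norm group thus contains $T'^{\times p}U_{T'}^2$. Take $T/T'$ unramified of degree $p$. The norm from $T$ to $T'$ maps $\langle-\pi\rangle\times\mu_{q-1}\times U_T^2$ into $T'^{\times p}U_{T'}^2$, and so $FT\subseteq M$.
\end{proof}

In the situation of (iii), both $\fI_n(F)$ and $\fI_n(M)$ are defined by the inequality $|z|<|\pi|^{n-1}$. Hence $\fI_n(F)=\fI_n(M)^{G(M/F)}$. The trace to $F$ of a generator of $\fI_n(M)$ therefore generates $\fI_n(F)$, and its norm resolvent is obtained by inflating characters. The functions $\tau$, $s$, $y$, $m_n$ and $\nu^{\rm t}$ are also invariant under inflation.

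\emph{It is thus enough to prove Theorem \ref{thm local} for $F=M$. In the rest of Part I we take $F=M$ and $\Gamma=P\rtimes\Delta$.}

\subsection{Characters}
Put
\[ \Lambda:=\pi^{-1}\cO_0,\qquad S:=\{[u]/\pi:u\in k\}\subset\Lambda.\]
Both sets are stable under $\Delta$. Fix a primitive $p$-th root of unity $\zeta_p$. For $b=[u]/\pi$ define a character of $P$ by $\lambda_b(g_a):=\zeta_p^{\Tr(ua)}$. By Lemma \ref{lem M}(ii), the map $b\mapsto\lambda_b$ is a $\Delta$-equivariant bijection from $S$ to the character group of $P$. We obtain a homomorphism
\[ \bb:R_\Gamma\to\Lambda^\Delta,\qquad\bb(\chi):=\sum_{b\in S}\langle\chi,\lambda_b\rangle_P\cdot b.\]
The group $\Lambda^\Delta=\Lambda\cap E$ is a direct summand of the $\ZZ_p$-module $\Lambda$. It is zero if $e>1$, and is spanned by $S\cap E$ if $e=1$.

Let $b\in S$ be non-zero, with stabiliser $\Delta_b$. Since $1/b$ is a uniformiser of $T$, the extension $T/E(b)$ is unramified. So $\Delta_b$ is cyclic, generated by its Frobenius element $\sigma_b$. Extend $\lambda_b$ to $P\Delta_b$ by making it trivial on $\Delta_b$. The irreducible characters of $\Gamma$ are those of $\Delta$ together with the pairwise distinct characters
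\[ \chi_{b,\phi}:=\ind_{P\Delta_b}^\Gamma(\lambda_b\phi),\]
where $b$ runs over representatives of the orbits of $\Delta$ on $S\setminus\{0\}$ and $\phi$ over the linear characters of $\Delta_b$.

For $\chi\in R_\Gamma$ let $\chi^\flat$ be the pullback of $\chi$ through $\Gamma\to\Delta\subseteq\Gamma$. For a function $f$ on $R_\Gamma$ put $f^\flat(\chi):=f(\chi^\flat)$. If $\chi=\chi_{b,\phi}$ and $N=E(b)$, then $\chi^\flat=\ind_{P\Delta_b}^\Gamma\phi$ and
\begin{equation}\label{values}
y(\chi)=1,\qquad y^\flat(\chi)=-\phi(\sigma_b),\qquad s(\chi)=q_N,\qquad\bb(\chi)=\Tr_{N/E}(b).
\end{equation}

\subsection{Gauss sums}
Choose a generator $\eta$ of $\fp_E^{-1}\fD_E^{-1}$ such that $\Psi_E(e\eta c)=\zeta_p^{\Tr(\bar c)}$ for all $c\in\cO_E$.

\begin{prop}\label{prop gauss}
For every $\chi\in R_\Gamma$ one has
\[ (\tau s^{-1}y^{-2})(\chi)=(\tau y^{-2})(\chi^\flat)\cdot{\det}_{\chi-\chi^\flat}(\rec_E(\eta))\cdot\Psi_E(-\eta\,\bb(\chi)).\]
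\end{prop}

\begin{proof}
Both sides are homomorphisms in $\chi$, and they agree on the characters of $\Delta$. So take $\chi=\chi_{b,\phi}$ and $N=E(b)$. View $\lambda:=\lambda_b$ and the unramified character $\phi$ as characters of $N^\times$.

The extension $N/E$ is tame with ramification index $e$. Hence $\eta$ generates $\fp_N^{-1}\fD_N^{-1}$, and $\Psi_N(\eta c)=\zeta_p^{\Tr(\bar c)}$ for $c\in\cO_N$. For $c'\in\cO_T$ the definition of $\lambda_b$ gives $\lambda({\rm N}_{T/N}(1+c'/b))=\zeta_p^{\Tr(\bar c')}$. As $T/N$ is unramified, it follows that
\begin{equation}\label{lambda}
\lambda(1+z)=\Psi_N(\eta bz)\qquad(z\in\fp_N).
\end{equation}
In particular $\lambda\phi$ has conductor $\fp_N^2$. Next, $\pi bx$ is fixed by $\Delta_b$ and has minimal polynomial $X^q-X-b$ over $N$. So $-b$ is a norm from $M^{\Delta_b}$, and $\lambda(-b)=1$.

We now make the classical evaluation of a Gauss sum of even conductor. In (\ref{gauss def}) take $c=-\eta b$ and write $u=u_0(1+z)$, with $u_0$ a Teichm\"uller lift and $z\in\fp_N/\fp_N^2$. By (\ref{lambda}), the sum over $z$ is a multiple of $\sum_z\Psi_N((1-u_0)\eta bz)$, which vanishes unless $u_0=1$. Thus
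\[ \tau(N,\lambda\phi)=q_N\,\lambda(\eta)\,\phi(-\eta b)\,\Psi_N(-\eta b).\]
Also $\phi(-\eta b)=\phi(\sigma_b)^{-2}\tau(N,\phi)$. Inductivity in degree zero now gives
\begin{equation}\label{tau ratio}
\tau(\chi-\chi^\flat)=q_N\,\phi(\sigma_b)^{-2}\,\lambda(\eta)\,\Psi_E(-\eta\Tr_{N/E}(b)).
\end{equation}
The determinant of $\chi-\chi^\flat=\ind(\lambda\phi-\phi)$ is the restriction of $\lambda$ to $E^\times$. So the claim follows from (\ref{values}).
\end{proof}

\section{Artin-Hasse units and normal basis generators}

\subsection{A group of units}
For $i\in\ZZ/d\ZZ$ put
\[ t_i:=\frac1{q-1}\sum_{a\in k^\times}[a]^{-p^i}(g_a-1)\in\cO_0[P],\qquad\gamma:=\frac1{q-1}\sum_{a\in k^\times}[a]^{-1}(\zeta_p^{\Tr(a)}-1).\]
Elements of this kind are the coordinates used by Raynaud \cite{Raynaud} for group schemes of type $(p,\dots,p)$. Modulo $(\zeta_p-1)^2$ one has $\zeta_p^{\Tr(a)}-1\equiv(\zeta_p-1)\sum_{j=0}^{d-1}[a]^{p^j}$, and so
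\begin{equation}\label{gamma}
\gamma\equiv\zeta_p-1\pmod{(\zeta_p-1)^2}.
\end{equation}
A change of variable gives $\lambda_{[u]/\pi}(t_i)=\gamma[u]^{p^i}$ for all $u\in k$. Comparing character values, we find
\begin{equation}\label{tp}
t_i^p=\gamma^{p-1}t_{i+1},\qquad|\gamma^{p-1}|=|p|.
\end{equation}

For $z=(z_0,\dots,z_{d-1})\in(\QQ_p^c)^d$ put $|z|:=\max_i|z_i|$. Let $\DD$ be the set of $z$ with $|\gamma z|<1$. Let $\AH(X)=\exp(\sum_{n\ge0}X^{p^n}/p^n)\in1+X\ZZ_p[[X]]$ be the Artin-Hasse series, and define
\[ \Theta(z):=\prod_{i=0}^{d-1}\AH(z_it_i)\in\QQ_p^c[P]^\times\qquad(z\in\DD).\]
The series converge because they do so at each character of $P$. For $r\in\QQ_p^c[P]$ we write $\|r\|$ for the largest absolute value of a coefficient of $r$.

\begin{lemma}\label{lem theta}
To each $z\in\DD$ one can attach a homomorphism $\xi_z:\Lambda\to\QQ_p^{c\times}$, with $\xi_z(b)=\lambda_b(\Theta(z))$ for $b\in S$, so that the following hold.
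\begin{itemize}
\item[(i)] For each finite extension $N$ of $T_0(\zeta_p)$, the map $z\mapsto\xi_z$ is a bijection from $\DD\cap N^d$ to $\Hom_{\ZZ_p}(\Lambda,U_N^1)$. Moreover $\max_{b\in S}|\xi_z(b)-\xi_{z'}(b)|=|\gamma|\,|z-z'|$.
\item[(ii)] $\Theta$ is injective. Its image is a group that contains $P$ and is stable under the action of $\Omega_{\QQ_p}$ on coefficients. As functions on $R_\Gamma$, one has $\Det(\Theta(z))=\xi_z\circ\bb$.
\item[(iii)] If $\rho:=\max(|z|,|z'|)\le1$ and $\Theta(z)\Theta(z')=\Theta(z'')$, then $|z''-z-z'|\le|p|\rho$.
\item[(iv)] If $|pz_i^p|\le1$ for all $i$, then $\|\Theta(z)\|\le\prod_i\max(1,|z_i|)^{p-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the Artin-Hasse-Shafarevich series in $d$ variables $Z=(Z_i)$,
\[ \cE_c(Z):=\exp\Bigl(\sum_{i=0}^{d-1}\sum_{n\ge0}\varphi^{i+n}(c)Z_i^{p^n}/p^n\Bigr)\qquad(c\in\cO_0).\]
(Compare \cite[\S4]{DDR} for a related use of the Artin-Hasse series.) The map $c\mapsto\cE_c$ is a homomorphism of $\ZZ_p$-modules, and $\cE_{[u]}(Z)=\prod_i\AH([u]^{p^i}Z_i)$. Since $\cO_0$ has a $\ZZ_p$-basis $c_1,\dots,c_d$ of Teichm\"uller lifts, every $\cE_c$ has coefficients in $\cO_0$. We put $\xi_z(c/\pi):=\cE_c(\gamma z)$. This agrees with $\lambda_b(\Theta(z))$ when $c/\pi=b\in S$.

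(i) The linear part of the $d$-tuple $(\cE_{c_j}(Z)-1)_j$ is the matrix $(\varphi^i(c_j))$, which is invertible over $\cO_0$. The tuple therefore has a compositional inverse with coefficients in $\cO_0$. Power series with integral coefficients do not increase distances on $\fp_N^d$, so the tuple defines an isometric bijection of $\fp_N^d$. This gives (i).

(ii) By (i), $\Theta$ is injective and $\xi_z\mapsto\Theta(z)$ is a homomorphism of groups. The element $g_a$ corresponds to the character $c/\pi\mapsto\zeta_p^{\Tr(a\bar c)}$. The image is Galois stable because $\Omega_{\QQ_p}$ permutes the $t_i$. Finally,
\[ \Det(\Theta(z))(\chi)=\prod_{b\in S}\xi_z(b)^{\langle\chi,\lambda_b\rangle_P}=\xi_z(\bb(\chi)).\]

(iii) The integral series $\cE_c(Z)\cE_c(Z')$ and $\cE_c(Z+Z')$ agree in degrees less than $p$. So $\xi_{z''}$ and $\xi_{z+z'}$ differ by at most $|\gamma|^p\rho^p$. Now apply (i).

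(iv) Write $n=pm+j$ with $0\le j<p$. By (\ref{tp}),
\[ \|z_i^nt_i^n\|\le|pz_i^p|^m|z_i|^j\le\max(1,|z_i|)^{p-1}.\]
The claim follows since $\AH$ has integral coefficients.
\end{proof}

The next result supplies all of the congruences at $p$ that are not contained in the tame theory.

\begin{coro}\label{cor key}
Let $\xi$ be a continuous homomorphism from $\Lambda^\Delta$ to the principal units of a finite extension of $\QQ_p$. If its values lie in $\QQ_p^{\ur}(\zeta_p)$, then $\xi\circ\bb\sim_p1$.
\end{coro}

\begin{proof}
The values lie in a finite unramified extension $N$ of $T_0(\zeta_p)$. Since $\Lambda^\Delta$ is a direct summand of $\Lambda$, Lemma \ref{lem theta}(i) shows that $\xi$ is the restriction of $\xi_z$ for some $z\in\DD\cap N^d$. By (\ref{gamma}), $\gamma$ is a uniformiser of $N$, and so $|z|\le1$. By Lemma \ref{lem theta}(iv), $\Theta(z)$ lies in the local ring $\cO_N[P]$. It has augmentation $1$ and is therefore a unit. Finally $N/\QQ_p$ is tame and $\xi\circ\bb=\Det(\Theta(z))$.
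\end{proof}

\subsection{The generator}

\begin{prop}\label{prop generator}
There is an element $\alpha\in M^\Delta$ such that $\fp_M^{1-q}=\cO_T[P]\alpha$ and $r:=\sum_{g\in P}g(\alpha)g^{-1}$ belongs to $\Theta(\DD)$.
\end{prop}

\begin{proof}
We write down an approximation to $r$ and correct it by a cohomological argument.

Let $\Gamma$ act on $M[P]$ by $h*(mg):=h(m)\,hgh^{-1}$. Lemma \ref{lem M}(ii) gives $h*t_i=\theta(h)^{p^i}t_i$, where $\theta(h)=h(\pi)/\pi$. Hence
\begin{equation}\label{action}
h*\Theta(z)=\Theta\bigl((\theta(h)^{p^i}h(z_i))_i\bigr)\qquad(z\in\DD\cap M^d).
\end{equation}
Since $\Theta$ is injective and commutes with $\Omega_M$, the group $\Theta(\DD)\cap M[P]$ is equal to $\Theta(\DD\cap M^d)$. For $n\ge0$ let $\cY_n$ be its subgroup of elements $v$ with $|\lambda_b(v)-1|<|p^n\gamma|$ for all $b\in S$. By Lemma \ref{lem theta}(i) one has $\cY_n=\Theta((p^n\fp_M)^d)$, and $\cY_0=\varprojlim\cY_0/\cY_n$. By Lemma \ref{lem theta}(iii) and (\ref{action}), the map $\Theta(z)\mapsto(\pi^{p^i}z_i)_i$ induces an isomorphism of $\Gamma$-modules
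\[ \cY_n/\cY_{n+1}\cong\bigoplus_{i=0}^{d-1}\pi^{p^i}p^n\fp_M/\pi^{p^i}p^{n+1}\fp_M.\]
Every ideal on the right has the form $\fI_m$ and so is free over $\cO_E[\Gamma]$. The quotients are thus cohomologically trivial, and successive approximation gives
\begin{equation}\label{H1}
H^1(\Gamma,\cY_0)=0.
\end{equation}

Since $|x|^q=|\pi|^{-1}\le|p|^{-1}$, we can define
\[ r_0:=\Theta(x,x^p,\dots,x^{p^{d-1}}).\]
By (\ref{action}), $r_0$ is fixed by $\Delta$. Since $|px^j|<1$ for $j<q$, Lemma \ref{lem M}(i) gives $g_a(x)^{p^i}\equiv x^{p^i}+[a]^{p^i}\pmod{\fp_M}$ for $0\le i<d$. Also, the series $\AH(X+Y)/\AH(X)-1-Y$ lies in the ideal $(XY,Y^2)$ of $\ZZ_p[[X,Y]]$. So, for $b=[u]/\pi$ and modulo elements of absolute value less than $|\gamma|$,
\[ \lambda_b\bigl((g_a*r_0)r_0^{-1}\bigr)\equiv1+\gamma\sum_{i=0}^{d-1}[ua]^{p^i}\equiv\zeta_p^{\Tr(ua)}=\lambda_b(g_a).\]
The second congruence uses (\ref{gamma}). As $P\subseteq\Theta(\DD)$, it follows that the map
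\[ g\delta\longmapsto\bigl((g\delta)*r_0\bigr)\,r_0^{-1}g^{-1}\qquad(g\in P,\ \delta\in\Delta)\]
takes values in $\cY_0$. It is a cocycle because $g\delta\mapsto g$ is one. By (\ref{H1}) there is an element $r\in r_0\cY_0$ with $(g\delta)*r=gr$ for all $g$ and $\delta$. Let $\alpha$ be the coefficient of the identity in $r$. These equations say that $\alpha\in M^\Delta$ and $r=\sum_{g\in P}g(\alpha)g^{-1}$.

Write $r=\Theta(z)$. By Lemma \ref{lem theta}(i) one has $|z_i-x^{p^i}|<1$, and so $|z_i|=|x|^{p^i}$. Lemma \ref{lem theta}(iv) now gives
\[ |\alpha|\le|x|^{(p-1)(1+p+\dots+p^{d-1})}=|x|^{q-1},\]
that is, $\alpha\in\fp_M^{1-q}$. This ideal is free over $\cO_T[P]$, say on $\alpha_0$, so $\alpha=c\,\alpha_0$ with $c\in\cO_T[P]$. The trace $\Tr_{M/T}(\alpha)$ is the augmentation of $r$, which is $1$. On the other hand, $\Tr_{M/T}(\alpha_0)\in T\cap\fp_M^{1-q}=\cO_T$. Hence $c$ has unit augmentation, and so is a unit.
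\end{proof}

\begin{remark}
If $p$ is odd, then $\lambda_b^{-1}=\lambda_{-b}$ and so $\lambda_b(r)\lambda_b^{-1}(r)=\xi_z(b)\xi_z(-b)=1$. Thus $\alpha$ generates a self-dual basis of $\cA_{M/T}$. For extensions of degree $p$ of an absolutely unramified field, such bases were constructed in \cite{Pickett}.
\end{remark}

\section{The proof of Theorem \ref{thm local}}

\subsection{The factorisation of resolvents}
Let $\beta\in\cO_0$ lift a normal basis generator of $k$ over the residue field of $E$. Then $\cO_{E'}=\cO_E[\langle\sigma\rangle]\beta$, and $r':=\sum_{g\in\langle\sigma\rangle}g(\beta)g^{-1}$ is a unit of $\cO_0[\langle\sigma\rangle]$. The element $\varpi_n:=e^{-1}\sum_{i=n}^{n+e-1}\pi^i$ is fixed by $\sigma$ and generates $\fp_T^n$ over $\cO_{E'}[C]$. Its resolvend is
\[ \rho_n:=\sum_{c\in C}c(\varpi_n)c^{-1}=\sum_{i=n}^{n+e-1}\pi^i\,\ee(\theta^i).\]
This description of the tame part is standard; see, for example, \cite[\S4]{ABCK}.

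Take $\alpha$ and $r$ from Proposition \ref{prop generator}. For $g\in P$ and $c\in C$, the element $gc\sigma^j$ sends $\alpha\varpi_n\beta$ to $g(\alpha)c(\varpi_n)\sigma^j(\beta)$. These products form an $\cO_E$-basis of $\fp_M^{1-q}\fp_T^n=\fI_n$. So $\alpha\varpi_n\beta$ generates $\fI_n$, and its resolvend is $r'\rho_nr$. By Lemma \ref{lem theta}(ii), the product $\prod_\omega\omega(r)$ is again of the form $\Theta(z)$. Writing $\xi$ for the restriction of the corresponding $\xi_z$ to $\Lambda^\Delta$, we obtain
\begin{equation}\label{factor}
\cN_n=Q'\cdot Q_n\cdot(\xi\circ\bb),\qquad Q':=\prod_\omega\Det(\omega(r')),\qquad Q_n:=\prod_\omega\Det(\omega(\rho_n)).
\end{equation}
Here $Q'\in\Det(\cO_0[\Gamma]^\times)$.

\subsection{Claim (i)}
The function $Q'Q_0$ sends $\chi$ to the norm resolvent, at $\chi|_\Delta$, of the generator $\varpi_0\beta$ of $\cO_T$. So (G2) for $T/E$ gives $Q'Q_0\sim_p\tau^\flat$ and $y^\flat\sim_p1$. The function $\chi\mapsto\det_{\chi-\chi^\flat}(\rec_E(\eta))$ belongs to $\Det(\Gamma)$. Proposition \ref{prop gauss} and (\ref{factor}) therefore give
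\[ \frac{\cN_0}{\tau s^{-1}y^{-2}}\sim_p\xi'\circ\bb,\qquad\text{where }\ \xi'(b):=\xi(b)\Psi_E(\eta b)\ \text{ for }b\in\Lambda^\Delta.\]
We claim that
\begin{equation}\label{field of values}
\xi'(\Lambda^\Delta)\subset\QQ_p^{\ur}(\zeta_p).
\end{equation}
If $e>1$, then $\Lambda^\Delta=0$. If $e=1$, then $Q_0=1$ and it suffices to consider a non-zero $b\in S\cap E$. In this case $\chi:=\chi_{b,1}$ is linear of order $p$, with $\chi^\flat=1$ and $\bb(\chi)=b$. By (\ref{tau ratio}) and (\ref{factor}),
\[ \frac{\cN_0(\chi)}{\tau(\chi)}=\frac{Q'(1)\,\xi'(b)}{q_E\,\chi(\rec_E(\eta))}.\]
The left side lies in $\QQ_p^{\ur}(\zeta_p)$ by (G1), and this proves (\ref{field of values}). Corollary \ref{cor key} now gives claim (i) for $n=0$.

For general $n$, note that $\rho_{n+1}=\rho_n\cdot(1-\ee(\theta^n)+\pi^e\ee(\theta^n))$. Hence
\[ (Q_{n+1}/Q_n)(\chi)=\prod_\omega\omega(\pi^e)^{\langle\chi,\omega\circ\theta^n\rangle_C}.\]
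Collect the $\omega$ that restrict to $\varphi^j$ on $E\cap T_0$, for $0\le j<f_E$. For these $\omega$ the exponent is $\langle\chi,\theta^{np^j}\rangle_C$. The product of the corresponding $\omega(\pi^e)$ is a conjugate of the norm of $\pi^e$ to $E\cap T_0$, and so is $pu_j$ with $u_j\in\cO_0^\times$. The contribution of $u_j$ is $\Det(1+(u_j-1)\ee(\theta^{np^j}))$, which is $\sim_p1$. Thus $\cN_{n+1}/\cN_n\sim_pp^{m_{n+1}-m_n}$, and (i) follows for all $n$.

\subsection{Claim (ii)}
Let $e$ be odd and $n=(1-e)/2$. By (i), (G1) and (\ref{adams}), it suffices to prove that $(\psi_{2,*}-1)(\cN_0)\sim_p\cN_n$. We treat the three factors in (\ref{factor}) in turn.

Both $Q'$ and $\psi_{2,*}(Q')$ are $\sim_p1$, by (D2).

For $0\le i<e$, the quotient $\theta^{2i}(\rho_0)/\theta^i(\rho_0)$ is $\pi^i$ if $i<e/2$ and $\pi^{i-e}$ otherwise. In both cases it equals $\theta^i(\rho_n)$. Since $\psi_2$ commutes with restriction and with the Galois action, $(\psi_{2,*}-1)(Q_0)=Q_n$.

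Finally, $\lambda_b^2=\lambda_{[2]b}$, where $[2]\in\ZZ_p$ is the Teichm\"uller lift of $2\in\FF_p$ (so $[2]=0$ if $p=2$). Hence $(\psi_{2,*}-2)(\xi\circ\bb)=\xi^{[2]-2}\circ\bb$, and the exponent $[2]-2$ is divisible by $p$. For $b\in\Lambda^\Delta$ one has $p^2\eta b\in\fD_E^{-1}$, so $\Psi_E(\eta b)^p\in\mu_p$. By (\ref{field of values}), the values of $\xi^{[2]-2}$ thus lie in $\QQ_p^{\ur}(\zeta_p)$. Corollary \ref{cor key} gives $(\psi_{2,*}-1)(\xi\circ\bb)\sim_p\xi\circ\bb$, as required.

\subsection{Claims (iii) and (iv)}
Let $\ell\ne p$. Suppose that a homomorphism $f$ on $R_\Gamma$ is trivial on the characters of $\Delta$, and that $f(\chi_{b,\phi})=c_b\,\phi(\sigma_b)^m$ for an integer $m$ and units $c_b$ of $\QQ_\ell^{\ur}$. Then
\[ f=\Det\Bigl(1+\sum_b\ee(\lambda_b)(c_b\sigma_b^m-1)\Bigr),\]
where $b$ runs over the chosen orbit representatives. The idempotents $\ee(\lambda_b)$ are orthogonal and have coefficients in $\ZZ_\ell[\zeta_p]$, and $\ee(\lambda_b)$ commutes with $\sigma_b$. So the element in brackets is an integral unit, and $f\sim_\ell1$.

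By (\ref{values}) and (\ref{tau ratio}) this applies to $s$, to $y/y^\flat$ and to $\tau/\tau^\flat$. Since $\tau^\flat\sim_\ell y^\flat$ by (G2), claim (iii) follows. As $y^\flat=\Det(1-\ee_C-\sigma\ee_C)$, we also obtain all of (iv) except the sign formula.

For that formula, assume that $e$ is odd. By Lemma \ref{y sign} one has $y^\flat(\psi_2(\chi))=(-1)^{\nu(\chi^\flat)}$ for symplectic $\chi$. This is the required value if $\chi=\mu+\bar\mu$ or if $\chi$ is trivial on $P$. It remains to show that $\nu(\chi^\flat)$ is even when $\chi=\chi_{b,\phi}$ is symplectic.

If $p=2$, then $\bar\chi=\chi_{b,\bar\phi}$. So $\phi$ would be real and $\chi$ would be induced from a real linear character, which is impossible. Thus $p$ is odd and $\bar\chi=\chi_{-b,\bar\phi}$, so that $-b$ lies in the orbit of $b$. The stabiliser $\Delta'$ of $\{\pm b\}$ then contains $\Delta_b$ with index two. It meets $C$ trivially, because $e$ is odd, and so it is cyclic. It follows that $\bar\chi=\chi_{b,\bar\phi}$ and hence that $\phi^2=1$. If $\phi$ were trivial, then $\chi$ would be induced from a character of a dihedral quotient of $P\Delta'$ and would be orthogonal. So $\phi$ has order two, and $\ind_{\Delta_b}^{\Delta'}\phi=\phi'+\bar\phi'$ with $\phi'$ of order four. Thus $\chi^\flat$ has the form $\mu+\bar\mu$, and $\nu(\chi^\flat)$ is even.

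Theorem \ref{thm local} is now proved.\qed

\section*{\large Part II: Projective ideals in number fields}

In this part $L/K$ is a weakly ramified Galois extension of number fields, of any degree, with group $G$. We first turn Theorem \ref{thm local} into formulas in relative algebraic $K$-theory and then project these formulas to the three classgroups.

\section{The relative elements}

\subsection{Notation}
We follow \cite[\S2.1]{BBH}. There are boundary homomorphisms
\[ \delta_G:\zeta(\QQ^c[G])^\times\to K_0(\ZZ[G],\QQ^c[G]),\qquad\delta_{G,\ell}:\zeta(\QQ_\ell[G])^\times\to K_0(\ZZ_\ell[G],\QQ_\ell[G]).\]
The kernel of $\delta_{G,\ell}$ is $\Det(\ZZ_\ell[G]^\times)$, and its target is regarded as a subgroup of $K_0(\ZZ[G],\QQ^c[G])$. The map $\partial^0:K_0(\ZZ[G],\QQ^c[G])\to\Cl(G)$ vanishes on the image of $\delta_G$.

Let $H_L$ be the free abelian group on the embeddings $L\to\QQ^c$, and let $\kappa_L:\QQ^c\otimes_\QQ L\to\QQ^c\otimes_\ZZ H_L$ be the isomorphism given by these embeddings. A projective ideal $\fI$ defines an element $[\fI,\kappa_L,H_L]$ of $K_0(\ZZ[G],\QQ^c[G])$, which $\partial^0$ sends to the class $[\fI]$.

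A \emph{sign function} is a map from the irreducible symplectic characters of $G$ to $\{\pm1\}$. Given a sign function $\epsilon$, use weak approximation to choose $\lambda\in\zeta(\QQ[G])^\times$ with $\sgn\lambda(\chi)=\epsilon(\chi)$ for all such $\chi$, and put
\[ \fs(\epsilon):=\delta_G(\lambda)-\sum_\ell\delta_{G,\ell}(\lambda),\qquad t(\epsilon):=\partial^0(\fs(\epsilon)).\]
The expression defining $\fs(\epsilon)$ vanishes for $\lambda\in\Det(\QQ[G]^\times)$. By the Hasse-Schilling-Maass theorem, this group consists of the $\lambda$ whose signs are all positive. So $\fs$ is a well-defined homomorphism, and $2\fs(\epsilon)=0$. If $W$ is the sign function given by the Artin root numbers, then $\fs(W)$ is the element $W^{\rm rel}_{L/K}$ of \cite[Lem.~4.3]{BBH} and $t(W)=W_{L/K}$.

For each finite place $v$ of $K$, of residue characteristic $\ell(v)$, fix a place $w$ of $L$ above $v$. We attach a subscript $v$ to the functions defined in Part I for $L_w/K_v$, and view them as functions on $R_G$ by restricting characters to the decomposition group $G_w$. Let $\cW$ be the set of wildly ramified places. Let $\Sigma$ be the set of places that divide the discriminant of $L$. Put
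\[ \tau_{L/K}:=\prod_{v\in\Sigma}\tau_v,\qquad\tau'_{L/K}:=\prod_{v\in\Sigma}\tau_vy_v^{-1},\qquad s_{L/K}:=\prod_{v\in\cW}s_v,\qquad s^{(2)}_{L/K}:=\prod_{v\mid2}s_v.\]
For $v\notin\Sigma$ one has $\tau_v=1$, so $\tau_{L/K}$ is the global Galois-Gauss sum. Put also $\tau_K^G(\chi):=\tau(\QQ,\ind_K^\QQ\mathbf 1)^{\chi(1)}$. Finally, for symplectic $\chi$ define
\[ \varepsilon(\chi):=(-1)^{\sum_v\nu_v(\chi)},\qquad\varepsilon^{\rm t}(\chi):=(-1)^{\sum_v\nu_v^{\rm t}(\chi)}.\]
Only places with non-abelian decomposition group contribute to these sums.

\subsection{The main results}
A $G$-stable fractional ideal $\fI$ of $L$ is projective over $\ZZ[G]$ if and only if it is locally free over $\cO_K[G]$. By \S\ref{local statement}, this means that for each $v$ its completion at $w$ is $\fI_{n(v)}(L_w)$ for some integer $n(v)$. Almost all of the $n(v)$ are zero, and all of them are zero for the ideal $\cB_{L/K}$ of the Introduction.

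\begin{theorem}\label{thm ideals}
For every $G$-stable fractional ideal $\fI$ of $L$ that is projective over $\ZZ[G]$,
\[ [\fI,\kappa_L,H_L]=\delta_G(\tau_K^G\,\tau'_{L/K}\,s_{L/K}^{-1})+\fs(W)-\sum_{v\in\cW}\delta_{G,\ell(v)}(y_v)+\sum_v\delta_{G,\ell(v)}\bigl(\ell(v)^{m_{v,n(v)}}\bigr).\]
\end{theorem}

If $\cA_{L/K}$ exists, we define, by the formulas used for odd degree in \cite{BBH},
\begin{align*}
\fa_{L/K}&:=[\cA_{L/K},\kappa_L,H_L]-\delta_G\bigl(\tau_K^G\cdot(\psi_{2,*}-1)(\tau'_{L/K})\bigr),\\
\fc_{L/K}&:=\sum_{v\in\cW}\delta_{G,\ell(v)}\bigl((1-\psi_{2,*})(y_v)\bigr).
\end{align*}
Tame places would contribute zero to the last sum, by (G2), (D1) and (D2).

\begin{theorem}\label{thm a}
Let $L/K$ be any weakly ramified Galois extension of number fields for which $\cA_{L/K}$ exists. Then
\[ \fa_{L/K}=\fc_{L/K}+\delta_G(s^{(2)}_{L/K})+\fs(W\varepsilon).\]
In particular, $\fa_{L/K}$ has finite order if and only if no $2$-adic place ramifies wildly.
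\end{theorem}

\subsection{The proofs}
The following lemma is Fr\"ohlich's passage from local to global results, stated in relative $K$-theory.

\begin{lemma}\label{assembly}
Let $\fI$ be as in Theorem \ref{thm ideals}. Let $\Phi\in\zeta(\QQ^c[G])^\times$ be such that $\Phi/\tau_{L/K}$ lies in $\zeta(\QQ[G])^\times$, and let $\epsilon$ be the sign function of this quotient. Suppose that elements $x_\ell\in\zeta(\QQ_\ell[G])^\times$, almost all equal to $1$, satisfy
\[ \prod_{v\mid\ell}\cN_{v,n(v)}\sim_\ell\Phi\,x_\ell\]
for every prime $\ell$. Then $[\fI,\kappa_L,H_L]=\delta_G(\tau_K^G\,\Phi)+\fs(W\epsilon)+\sum_\ell\delta_{G,\ell}(x_\ell)$.
\end{lemma}

\begin{proof}
By \cite[Lem.~2.2]{BBH},
\[ [\fI,\kappa_L,H_L]=\sum_\ell\delta_{G,\ell}(\vartheta_{1,\ell}\,\vartheta_2^{-1})+\delta_G(\vartheta_2\vartheta_3).\]
Here $\vartheta_2$ is the norm resolvent of a normal basis generator of $L/K$, and $\vartheta_{1,\ell}$ is that of a generator of $\ZZ_\ell\otimes\fI$ over $\ZZ_\ell\otimes\cO_K[G]$. Further, $\vartheta_3(\chi)=\delta_K^{\chi(1)}$ for a square root $\delta_K$ of the discriminant $d_K$. Since $\tau(\QQ,\ind_K^\QQ\mathbf 1)^2=d_K$, one has $\delta_G(\vartheta_3)=\delta_G(\tau_K^G)$.

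We use three results of Fr\"ohlich, none of which depends on ramification \cite[Chap.~III, \S\S2--4]{Froehlich} (see also \cite[pp.~555--556]{BB}). First, for suitable generators, $\vartheta_{1,\ell}$ agrees with $\prod_{v\mid\ell}\cN_{v,n(v)}$ up to an element of $\Det(G)$. Second, $\vartheta_2/\tau_{L/K}$ lies in $\zeta(\QQ[G])^\times$. Third, the sign function of this quotient is $W$.

Hence $\lambda:=\vartheta_2/\Phi$ lies in $\zeta(\QQ[G])^\times$ and has sign function $W\epsilon$, and $\vartheta_{1,\ell}\vartheta_2^{-1}\sim_\ell x_\ell\lambda^{-1}$. Both sides of the last relation lie in $\zeta(\QQ_\ell[G])^\times$, so by (D1) they have the same image under $\delta_{G,\ell}$. Substituting this in the displayed formula gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm ideals}]
For a prime $\ell$ put $y_{(\ell)}:=\prod_{v\in\cW,\,v\mid\ell}y_v$, and define $f_\ell$ by
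\begin{equation}\label{fell}
\prod_{v\mid\ell}\tau_vs_v^{-1}y_v^{-2}=f_\ell\cdot\tau'_{L/K}\,s_{L/K}^{-1}\,y_{(\ell)}^{-1}.
\end{equation}
Then $f_\ell$ is a product of powers of $\tau_v/y_v$ and $s_v$ for places $v\nmid\ell$, and of $y_v$ for tame places $v\mid\ell$. By Theorem \ref{thm local}(iii) and (G2) one has $f_\ell\sim_\ell1$. By Theorem \ref{thm local}(i), Lemma \ref{assembly} therefore applies with
\[ \Phi=\tau'_{L/K}\,s_{L/K}^{-1},\qquad x_\ell=y_{(\ell)}^{-1}\prod_{v\mid\ell}\ell^{\,m_{v,n(v)}}.\]
The sign function $\epsilon$ is trivial by Lemma \ref{y sign}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm a}]
By (G1), $f_\ell$ lies in $\zeta(\QQ_\ell^{\ur}[G])^\times$, so $\psi_{2,*}(f_\ell)\sim_\ell1$ by (\ref{adams}). The wild inertia groups are elementary abelian. Hence $\psi_{2,*}(s_v)=s_v$ if $v\nmid2$, and $\psi_{2,*}(s_v)=1$ if $v\mid2$. Apply $\psi_{2,*}-1$ to (\ref{fell}) and use Theorem \ref{thm local}(ii). This shows that Lemma \ref{assembly} applies to $\cA_{L/K}$ with
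\begin{equation}\label{Phi}
\Phi=(\psi_{2,*}-1)(\tau'_{L/K})\cdot s^{(2)}_{L/K},\qquad x_\ell=(1-\psi_{2,*})(y_{(\ell)}).
\end{equation}
Note that $\Phi/\tau_{L/K}\in\zeta(\QQ[G])^\times$ by (G1).

It remains to compute the sign of $\Phi/\tau_{L/K}$ at a symplectic character $\chi$. Like the authors of \cite{ABCK}, we use the theorem of Fr\"ohlich and Queyrut \cite{FQ} that global root numbers of orthogonal representations are equal to $1$. For real-valued $\phi$, the number $\tau_{L/K}(\phi)$ is a positive multiple of $W(\phi)W_\infty(\phi)^{-1}$ (see \cite[Chap.~I, (5.22)]{Froehlich}). Here $W_\infty(\phi)$ is the product, over the real places of $K$, of $i^{-(\phi(1)-\phi(c))/2}$, with $c$ a corresponding complex conjugation.

Take $\phi=\psi_2(\chi)={\rm Sym}^2\chi-\wedge^2\chi$. This is a difference of orthogonal characters, so $W(\phi)=1$. Also $\phi(c)=\chi(c^2)=\phi(1)$, so $W_\infty(\phi)=1$. Thus $\tau_{L/K}(\psi_2(\chi))>0$. Since $\tau_{L/K}(\chi)$ is real, Lemma \ref{y sign} now gives
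\begin{equation}\label{jacobi sign}
\sgn\bigl(\Phi(\chi)/\tau_{L/K}(\chi)\bigr)=\sgn\tau'_{L/K}(\psi_2(\chi)-2\chi)=\varepsilon(\chi).
\end{equation}
This proves the formula for $\fa_{L/K}$.

The elements $\fc_{L/K}$ and $\fs(W\varepsilon)$ have finite order. Every function in the kernel of $\delta_G$ has values that are algebraic units. So $\delta_G(s^{(2)}_{L/K})$ has finite order only if $s^{(2)}_{L/K}=1$, and this gives the last assertion.
\end{proof}

\section{Classes, metric structures and hermitian structures}

\subsection{The general case}
Bley, Burns and Hahn \cite[\S3]{BBH} define homomorphisms $\Pi_G^{\rm met}$ and $\Pi_G^{\rm herm}$ from $K_0(\ZZ[G],\QQ^c[G])$ to the arithmetic classgroup and to the extended hermitian classgroup. By \cite[Prop.~3.3]{BBH},
\[ \Pi_G^{\rm met}([\fI,\kappa_L,H_L])=[\fI,h_{L,\bullet}]-[H_L,\mu_{L,\bullet}],\qquad\Pi_G^{\rm herm}([\fI,\kappa_L,H_L])=\Disc(\fI,t_{L/K}),\]
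where $h_{L,\bullet}$ and $\mu_{L,\bullet}$ are the standard metrics and $t_{L/K}$ is the trace form. By definition, $\Pi_G^{\rm met}(\delta_G(f))$ depends only on the complex absolute value $|f|$, and $\Pi_G^{\rm herm}(\delta_G(f))$ depends only on the values of $f$ at symplectic characters. The next two results therefore determine both invariants for $\cB_{L/K}$ and for $\cA_{L/K}$.

\begin{coro}\label{cor B}
For every weakly ramified Galois extension $L/K$, the element
\[ [\cB_{L/K},\kappa_L,H_L]-\delta_G(\tau_K^G\,\tau_{L/K}\,s_{L/K}^{-1})-\fs(W)\]
is killed by $\partial^0$, $\Pi_G^{\rm met}$ and $\Pi_G^{\rm herm}$. In particular, $[\cB_{L/K}]=W_{L/K}$ in $\Cl(G)$.
\end{coro}

\begin{proof}
For $v\in\cW$, Theorem \ref{thm local}(iv) and (D1) give
\[ \delta_{G,\ell(v)}(y_v)=\sum_\ell\delta_{G,\ell}(y_v/y_v^\flat)=\delta_G(y_v/y_v^\flat).\]
By Theorem \ref{thm ideals}, the element in question is thus $\delta_G(h)$ for some $h$ of finite order in $\Det(\QQ[G]^\times)$. The values of $h$ are roots of unity. At symplectic characters they are positive, and so are equal to $1$.
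\end{proof}

\begin{coro}\label{cor A}
Assume that $\cA_{L/K}$ exists.
\begin{itemize}
\item[(i)] One has $\fc_{L/K}=\delta_G(h)+\fs(\varepsilon\varepsilon^{\rm t})$, where $h\in\zeta(\QQ[G])^\times$ has finite order and agrees with $\varepsilon\varepsilon^{\rm t}$ on symplectic characters.
\item[(ii)] One has $[\cA_{L/K},\kappa_L,H_L]=\delta_G(\tau_K^G\,u)+\fs(W\varepsilon^{\rm t})$, where $|u|=1$ and $u(\chi)=\varepsilon^{\rm t}(\chi)\sgn\tau_{L/K}(\chi)$ for every symplectic $\chi$.
\item[(iii)] In $\Cl(G)$ one has $[\cA_{L/K}]=W_{L/K}+t(\varepsilon^{\rm t})$. In particular, $2[\cA_{L/K}]=0$.
\end{itemize}
\end{coro}

\begin{proof}
(i) Put $h:=\prod_{v\in\cW}(1-\psi_{2,*})(y_v/y_v^\flat)$. By Theorem \ref{thm local}(iv), (D1) and (D2) one has $\fc_{L/K}=\sum_\ell\delta_{G,\ell}(h)$. The values of $h$ at symplectic characters are given by Lemma \ref{y sign} and Theorem \ref{thm local}(iv). The claim now follows from the definition of $\fs$.

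(ii) Take $u:=\Phi h$ with $\Phi$ as in (\ref{Phi}). The formula follows from (i) and Theorem \ref{thm a}, and the signs of $u$ from (\ref{jacobi sign}). It remains to show that $|\Phi|=1$. One has $|\tau_v(\chi)|^2=q_{K_v}^{a_v(\chi)}$, where $a_v(\chi)=\chi(1)-\langle\chi,1\rangle_{I_w}+\sw_v(\chi)$ and $I_w$ is the inertia group. If $v\nmid2$, then $|I_w|$ is odd and $a_v(\psi_2(\chi))=a_v(\chi)$. If $v\mid2$, then each irreducible character of $I_w$ that is non-trivial on $P_w$ is induced from a quadratic character of $P_w$. Its Swan conductor and its Frobenius-Schur indicator are both $1$. Hence $\langle\psi_2(\chi),1\rangle_{I_w}=\langle\chi,1\rangle_{I_w}+\sw_v(\chi)$, and so $a_v(\psi_2(\chi))=a_v(\chi)-2\sw_v(\chi)$. These two cases give $|\Phi|=1$.

(iii) Apply $\partial^0$ to (ii).
\end{proof}

\begin{remark}
The function $\varepsilon^{\rm t}$ is trivial if none of the groups $G_w/P_w$ has an irreducible symplectic character. This holds if $L/K$ is locally abelian. It also holds if $G$ is nilpotent and $\cA_{L/K}$ exists, since $G_w/P_w$ is then the product of a group of odd order and a cyclic group. So Erez's conjecture $[\cA_{L/K}]=W_{L/K}$ is true for all weakly ramified extensions of these two kinds.
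\end{remark}

\subsection{Extensions of odd degree}
In the next result $\varepsilon^{\rm met}_{L/K}$ and $\varepsilon^{\rm herm}_{L/K}$ are the classes defined in terms of twisted Galois-Gauss sums in \cite[Th.~5.1]{BBH}.

\begin{coro}\label{cor odd}
Let $L/K$ be any weakly ramified Galois extension of odd degree.
\begin{itemize}
\item[(i)] One has $\fa_{L/K}=\fc_{L/K}$. This element is killed by the least common multiple of the residue degrees in $L/K$ of the places in $\cW$.
\item[(ii)] The images of $\fa_{L/K}$ under $\Pi_G^{\rm met}$, $\Pi_G^{\rm herm}$ and $\partial^0$ are zero. Hence
\[ [\cA_{L/K},h_{L,\bullet}]=\varepsilon^{\rm met}_{L/K},\qquad\Disc(\cA_{L/K},t_{L/K})=\varepsilon^{\rm herm}_{L/K},\qquad[\cA_{L/K}]=0.\]
\end{itemize}
\end{coro}

\begin{proof}
There are no irreducible symplectic characters and no wild $2$-adic places, so Theorem \ref{thm a} gives $\fa_{L/K}=\fc_{L/K}$. In odd degree, $(1-\psi_{2,*})(y_v)$ sends the character of $V$ to the determinant of inverse Frobenius on $V^{I_w}$. Its order thus divides the residue degree at $v$, which proves (i). Claim (ii) follows from Corollary \ref{cor A}(i) and \cite[Th.~5.1(ii)--(iv)]{BBH}.
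\end{proof}

Claim (i) is \cite[Conj.~10.7]{BBH}. Claim (ii) shows that, in odd degree, the projections of $\fc_{L/K}$ discussed in \cite[Rem.~8.6]{BBH} always vanish.

\subsection{Two examples in even degree}

\begin{exam}
Let $L/K=\QQ(i)/\QQ$, and write a function on $R_G$ as the pair of its values at the trivial and the non-trivial character. The ideal $\cA_{L/K}$ is free on $(1+i)/2$, which has resolvent $(1,i)$. One has $\tau'_{L/K}=(-1,2i)$, so $(\psi_{2,*}-1)(\tau'_{L/K})=(1,i/2)$. Thus $\fa_{L/K}=\delta_G((1,2))$, whereas $\fc_{L/K}=\delta_{G,2}((1,-1))=0$. This agrees with Theorem \ref{thm a}, since $s^{(2)}_{L/K}=(1,2)$.
\end{exam}

\begin{exam}\label{ex quaternion}
By (\ref{jacobi sign}), the class defined by the signs of the modified Galois-Jacobi sums is $t(\varepsilon)$. For tame extensions $\varepsilon=\varepsilon^{\rm t}$, and Corollary \ref{cor A}(iii) recovers \cite[Th.~1.5]{ABCK}. We construct a weakly ramified extension for which
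\[ [\cA_{L/K}]\ne W_{L/K}+t(\varepsilon)\qquad\text{and}\qquad\partial^0(\fc_{L/K})\neq0.\]

Let $G=C_3\rtimes C_4$ be the quaternion group of order $12$, and $\chi$ its unique irreducible symplectic character. In \S\ref{standard} take $E=\QQ_3$, $e=1$ and $[T:E]=4$. Then $P\cong\FF_3[\Delta]$ has a quotient of order $3$ on which $\sigma$ acts by $-1$. This gives a weakly ramified extension $F/\QQ_3$ with group $G$ and inertia group $C_3$. By Krasner's lemma it is the completion, at a place $v_0$, of a $G$-extension $L_0/K_0$ of number fields.

By weak approximation there is an extension $K/K_0$ of degree $12$ with
\[ K\otimes_{K_0}K_{0,v_0}\cong\QQ_3\times F^{C_6}\times(F^{C_4})^3,\]
and with $K\otimes_{K_0}K_{0,v}\cong L_0\otimes_{K_0}K_{0,v}$ at every other finite place $v$ that ramifies in $L_0$. Put $L:=L_0K$. Then $L/K$ is weakly ramified with group $G$. It ramifies at exactly two finite places, both wild with inertia group $C_3$, and their decomposition groups are $G$ and $C_6$. So $\cA_{L/K}$ exists, $\varepsilon(\chi)=-1$ and $\varepsilon^{\rm t}(\chi)=1$. By Corollary \ref{cor A} one has $[\cA_{L/K}]=W_{L/K}$ and $\partial^0(\fc_{L/K})=t(\varepsilon)$.

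Finally, $t(\varepsilon)\ne0$, by an argument that goes back to Fr\"ohlich \cite{Froehlich74}. Otherwise some $\lambda\in\zeta(\QQ[G])^\times$ with $\lambda(\chi)<0$ would lie in $\Det(\ZZ_\ell[G]^\times)$ for all $\ell$. Its values would be units. So $\lambda(\chi)=-1$, and $\lambda(\phi+\bar\phi)=1$ for a linear character $\phi$ of order four. But $\chi$ and $\phi+\bar\phi$ agree on $3$-regular elements, which forces $\lambda(\chi)\equiv\lambda(\phi+\bar\phi)\pmod3$. This is a contradiction.
\end{exam}

\end{document}
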